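\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\lap}{\partial_z\partial_{\bar z}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
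\newcommand{\Ka}{K\"{a}hler}

\begin{document}

\title{The Kobayashi pseudometric of Vaisman and Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Kobayashi--Royden pseudometric vanishes identically on every compact \Ka\ or Vaisman manifold with nef anticanonical bundle. This settles Kobayashi's conjecture that the Kobayashi pseudodistance of a Calabi--Yau manifold is zero. In the \Ka\ case we prove the logarithmic version as well. An example shows that for Vaisman manifolds the vanishing of the topological first Chern class is not enough.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with holomorphic discs in \Ka\ manifolds and in their nearest non-\Ka\ relatives, the Vaisman manifolds. A Hermitian metric $\Omega$ is locally conformally \Ka\ (LCK) if $d\Omega=\theta\wedge\Omega$ for a closed one-form $\theta$, and it is Vaisman if $\theta$ is non-zero and parallel.

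N. Istrati proved in \cite{is} that every compact non-\Ka\ toric LCK manifold carries a Vaisman metric. Her argument rests on a dense orbit of $(\CC^*)^n$ in the \Ka\ cover. Like the open orbit of a toric \Ka\ manifold, this orbit has a holomorphic volume form with logarithmic poles at infinity, and it contains arbitrarily large holomorphic discs in every direction. Both properties make sense without a group action, and one may ask whether the first forces the second.

The size of the discs in a complex manifold $Y$ is measured by the Kobayashi--Royden pseudometric
\[k_Y(v)=\inf\{1/R \mid f:\{|z|<R\}\to Y \text{ holomorphic},\ f'(0)=v\},\]
whose integrated form is the Kobayashi pseudodistance $d_Y$ \cite{ro}. In 1976, S. Kobayashi \cite{ko} asked whether $d_Y\equiv0$ on every compact \Ka\ manifold of semipositive Ricci curvature. The Calabi--Yau case has become known as Kobayashi's conjecture. The answer is positive for Fano manifolds, which are rationally connected, and for projective K3 surfaces by S. Mori and S. Mukai \cite{mm}. L. Kamenova, S. Lu and M. Verbitsky \cite{klv} treated all K3 surfaces and many hyperk\"ahler manifolds, see also \cite{kl}. In the logarithmic setting, G. Buzzard and S. Lu \cite{bl} treated the complement of a smooth plane cubic. These proofs depend on special subvarieties or fibrations.

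Recently, OpenAI \cite{oai} introduced a variational method for discs and proved that compact hyperbolic \Ka\ manifolds have ample canonical bundle. The \Ka\ assumption was weakened by X. Qin and Y. Tian in \cite{qt1}, and removed by them in \cite{qt2} and by Y. Li, H. Sun, Z. Wang and X. Zhou in \cite{lswz}. It is also shown in \cite{qt2} that pseudo-Kobayashi hyperbolic projective varieties are of general type, and S. Zhang \cite{zh} extracted from the method a pointwise comparison of volume forms. For a Calabi--Yau manifold, results of this kind say that $k_Y$ degenerates. They do not say that it vanishes in a prescribed direction, and as far as we know the conjecture has remained open, even for a general quintic threefold. Our main result proves it in a stronger form, together with its Vaisman analogue.

\begin{theoremA}
Let $Y$ be one of the following connected complex manifolds:
\begin{enumerate}
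\item a compact Vaisman manifold with $-K_Y$ nef;
\item the complement $X\setminus D$ of a simple normal crossing divisor $D$, possibly empty, in a compact \Ka\ manifold $X$ with $-(K_X+D)$ nef.
\end{enumerate}
Then for every holomorphic germ $h:(\CC,0)\to Y$, every $k\geq1$ and every $R>0$, there is a holomorphic map $\{|z|<R\}\to Y$ with the same $k$-jet at $0$ as $h$. In particular, $k_Y\equiv0$ and $d_Y\equiv0$.
\end{theoremA}

The proof is given in Section \ref{proofA}, and its idea is the following. Let $a(s)$ be the least area of a unit disc with the $k$-jet of $h(e^{s/2}z)$. We have to show that $a$ never becomes infinite. Along a minimising disc, choose a holomorphic frame of the tangent bundle which is unitary on the boundary. In this frame, the Levi form of the area is bounded from below on polynomial variations of given degree, by minimality. Its trace is bounded from above, by the sign of the Ricci curvature. Hence it is bounded from above in each single direction, and in particular in the one which dilates the jet. This gives an inequality $a''\leq Ca'$ in a weak sense, which forbids blow-up.

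The obstacle to this plan is that a minimising sequence may lose its jet in a rational curve which bubbles off at the centre. Here Vaisman geometry is needed even for the \Ka\ statement. Every projective manifold is the base of a Vaisman manifold, which has no rational curves, and a similar torus bundle exists over every compact \Ka\ manifold. We minimise in the total space. Its metrics are not \Ka, but their torsion can be made small, and the remaining error term has the right sign.

We take from \cite{oai} the use of dilations to obtain boundary regularity, the boundary-unitary frames, and the formula for the trace of the Levi form. Plurinegative metrics appear in this context in \cite{qt1}. What we add is the least area function $a$, the bound on individual variations which gives its differential inequality, and the passage to torus bundles. The first two are modelled on the study of the isoperimetric profile \cite{bp} and on Mori's count of deformations with fixed points \cite{mo}.

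Section 2 fixes the notation and recalls the results that we quote. In Section 3 we construct the torus bundles and their metrics, and in Section 4 we compute the second variation of the area of a disc. Section 6 contains examples and discusses the limits of the result.

\section{Preliminaries on Hermitian Geometry}

\subsection{Definitions and Notations}

For a real $(1,1)$-form $\alpha=i\sum\alpha_{j\bar l}\,dz^j\wedge d\bar z^l$ and a $(1,0)$-vector $v$, we write $\alpha(v)=\sum\alpha_{j\bar l}v^j\bar v^l$. A Hermitian metric is a positive $(1,1)$-form $\Omega$, and $|v|^2=\Omega(v)$. Its Chern--Ricci form and the size of its torsion are
\[\Ric(\Omega)=-\ddb\log\det(\Omega_{j\bar l}),\qquad \tau(\Omega)=\sup_{|u|=|v|=|w|=1}|\partial\Omega(u,v,\bar w)|.\]

\begin{definition}
A real $(1,1)$-form $\alpha$ is \textit{plurinegative} if $F^*(\ddb\alpha)\leq0$ for every holomorphic map $F$ defined on an open subset of $\CC^2$. A line bundle on a compact Hermitian manifold $(M,\Omega)$ is \textit{nef} if for every $\eps>0$ it has a smooth metric with curvature form $\geq-\eps\Omega$.
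\end{definition}

We need two existence theorems for the Monge--Amp\`ere equation.

\begin{theorem}[\cite{ch}]\label{cherrier}
Let $(M,\Omega)$ be a compact Hermitian manifold of dimension $n$, $u$ a smooth real function and $\eps>0$. There is a unique smooth $\phi$ with $\Omega+\ddb\phi>0$ and $(\Omega+\ddb\phi)^n=e^{\eps\phi-u}\Omega^n$.
\end{theorem}

\begin{theorem}[\cite{cy,rk,ty}]\label{chengyau}
Let $(X,\omega_X)$ be a compact \Ka\ manifold, $D$ a simple normal crossing divisor and $\Theta$ the curvature form of a smooth metric on $-(K_X+D)$. Then $X\setminus D$ has a complete \Ka\ metric $\omega'=\omega_X+\ddb\phi$ of bounded curvature, such that $\phi$ is bounded above, $\omega'$ dominates a positive multiple of $\omega_X$, and
\[\Ric(\omega')=-\omega'+\omega_X+\Theta.\]
\end{theorem}

For $D=0$ this is the Aubin--Yau theorem. In general, let $s_j$ be sections defining the components of $D$, with sufficiently small norms, and let $\phi_0=-\sum\log(\log|s_j|^2)^2$. Regard the metric on $-(K_X+D)$ as a volume form $\Psi$ on $X\setminus D$, and put $d=\dim X$. By \cite{rk,ty}, the metric $\omega_P=\omega_X+\ddb\phi_0\geq\omega_X/2$ is complete and has bounded geometry in quasi-coordinates, in which $\log(e^{\phi_0}\Psi/\omega_P^d)$ is bounded with all its derivatives. The theorem of Cheng and Yau then solves $(\omega_X+\ddb\phi)^d=e^\phi\Psi$, with $\phi-\phi_0$ bounded with all its derivatives and with $\omega'$ uniformly equivalent to $\omega_P$. This is the statement above.

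\subsection{Discs of Bounded Area}

Let $\Delta\subset\CC$ be the unit disc and $dS$ the Lebesgue measure. A \textit{disc} in a Hermitian manifold $(N,\Omega)$ is a holomorphic map $f:\Delta\to N$. Its \textit{area} is
\[A(f)=\frac1\pi\int_\Delta|f'|^2\,dS.\]
We write $f_r(z)=f(rz)$. The mean of a function $u$ on the circle $|z|=r$ is denoted by $\mean{u}_r$, and $\norm{\cdot}$ is the norm of the Hardy space $H^2$, so that $\norm{p}^2=\sup_r\mean{|p|^2}_r$. If $u$ is continuous on $\bar\Delta$ and smooth on $\Delta$, with integrable Laplacian, then Green's formula and the mean value theorem give
\begin{equation}\label{green}
\frac1\pi\int_\Delta\lap u\,dS=\lim_{r\to1}\frac{\mean{u}_1-\mean{u}_r}{2(1-r)}.
\end{equation}

\begin{definition}
A Hermitian manifold $(N,\Omega)$ is \textit{tame} if it is complete and:
\begin{itemize}
\item[(T1)] every sequence of discs with the same centre and with bounded area has a subsequence converging locally uniformly to a disc in $N$;
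\item[(T2)] there are $\eps_1,C_1>0$ such that $|f'(0)|^2\leq C_1A(f)$ for every disc with $A(f)\leq\eps_1$.
\end{itemize}
\end{definition}

\begin{lemma}\label{tame}
Property (T2) holds if the Chern curvature of $\Omega$ is bounded. A compact Hermitian manifold without rational curves is tame.
\end{lemma}

\begin{proof}
Bounded curvature gives $\lap|f'|^2\geq-C|f'|^4$, and (T2) is the mean value inequality \cite[Lemma~4.3.2]{ms}. Let now $N$ be compact. If a sequence of discs of bounded area has locally bounded derivatives, it subconverges by Ascoli's theorem. Otherwise, Brody's reparametrisation \cite{br} gives a non-constant map $\CC\to N$ of finite area. By Bishop's theorem \cite{bi}, the closure of its graph in $\PP^1\times N$ is analytic, so the map extends to a rational curve.
\end{proof}

\section{Vaisman Systems}

In this section we isolate the properties of Vaisman manifolds that we use, and show that they can be realised over any compact \Ka\ manifold.

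\begin{definition}
A \textit{Vaisman system} on a compact connected complex manifold $M$ consists of commuting holomorphic vector fields $Z_1,\ldots,Z_m$, of $(1,0)$-forms $\eta_1,\ldots,\eta_m$ with $\eta_j(Z_l)=\delta_{jl}$, and of a $d$-exact real $(1,1)$-form $\omega$. Setting $\nu=i\sum\eta_j\wedge\bar\eta_j$, we require that:
\begin{itemize}
\item[(V1)] $\omega$ and the $d\eta_j$ are \textit{horizontal}, i.e. their contractions with all $Z_l$ and $\bar Z_l$ vanish;
\item[(V2)] $\Omega_0=\omega+\nu$ is a Hermitian metric;
\item[(V3)] $\nu$ is plurinegative.
\end{itemize}
\end{definition}

Note that $\omega\geq0$, with kernel spanned by the $Z_j$. By Cartan's formula, the real and imaginary parts of the $Z_j$ generate holomorphic isometries of $\Omega_0$. To check (V3) we will use two identities for a $(1,0)$-form $\eta$, both obtained by direct differentiation:
\begin{equation}\label{ddbeta}
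\ddb(i\eta\wedge\bar\eta)=
\begin{cases}
-\beta\wedge\beta&\text{if }d\eta=i\beta,\text{ with }\beta\text{ real of type }(1,1),\\
\phantom{-}\sigma\wedge\bar\sigma&\text{if }d\eta=\sigma\text{ is of type }(2,0).
\end{cases}
\end{equation}

\begin{lemma}\label{system}
A compact Vaisman manifold carries a Vaisman system with $m=1$. For every compact connected \Ka\ manifold $(X,\omega_X)$, there are a manifold $M$ with a Vaisman system and a surjective holomorphic submersion $\pi:M\to X$, such that $\ker d\pi$ is spanned by the $Z_j$ and $\omega=\pi^*\omega_X$.
\end{lemma}

\begin{proof}
Let $\Omega_0$ be a Vaisman metric. The $(1,0)$-part of the Lee field is holomorphic and of constant length. Let $Z$ be its normalisation, $\eta$ the dual $(1,0)$-form, and $\omega=\Omega_0-i\eta\wedge\bar\eta$. Vaisman's identity \cite[Proposition~8.3]{ov} says that $d\eta$ is a non-zero constant real multiple of $i\omega$. So $\omega$ is exact, (V1) holds, and (V3) follows from \eqref{ddbeta}.

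For the second assertion we use the standard complex structures on torus bundles, cf. \cite{ggp}. Let $\gamma_1,\ldots,\gamma_b$ be a basis of the real harmonic $2$-forms of $(X,\omega_X)$, consisting of forms with integral classes. There is a principal $\TT^b$-bundle $P\to X$ with connection forms $\alpha_j$ such that $d\alpha_j=\gamma_j$; we omit pull-backs from the notation. For a complex harmonic form $\beta=\sum t_j\gamma_j$, put $\alpha_\beta=\sum t_j\alpha_j$, so that $d\alpha_\beta=\beta$. In particular, $\omega_X$ is exact on $P$.

Choose a basis $\omega_1,\ldots,\omega_q$ of the real harmonic $(1,1)$-forms, so close to $\omega_X$ that all of them are positive, and a basis $\sigma_1,\ldots,\sigma_l$ of the holomorphic $2$-forms. Then $b=q+2l$. Let $M=P\times\TT^q$, let $\theta_1,\ldots,\theta_q$ be the standard closed one-forms on the second factor, and set
\[\eta_j=\theta_j+i\alpha_{\omega_j}\quad(1\leq j\leq q),\qquad \eta_{q+j}=\alpha_{\sigma_j}\quad(1\leq j\leq l).\]
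By the Hodge decomposition, these forms and their conjugates restrict to a coframe on each fibre of $\pi:M\to X$. Declare the $\eta_j$ and the $(1,0)$-forms of $X$ to be of type $(1,0)$. This almost complex structure is integrable, because $d\eta_j=i\omega_j$ and $d\eta_{q+j}=\sigma_j$ have no $(0,2)$-part. It is preserved by $\TT^{b+q}$. The vertical $(1,0)$-fields $Z_j$ dual to the $\eta_j$ are constant linear combinations of the generators of this action, so they are holomorphic and commute.

Conditions (V1) and (V2) are clear. By \eqref{ddbeta}, $\ddb\nu=-\sum\omega_j^2+\sum\sigma_j\wedge\bar\sigma_j$. If the $\sigma_j$ are chosen small enough, this form is non-positive on every complex $2$-plane tangent to $X$, which gives (V3).
\end{proof}

\begin{lemma}\label{norational}
A manifold with a Vaisman system contains no rational curves.
\end{lemma}

\begin{proof}
Let $g:\PP^1\to M$ be holomorphic. As $\omega$ is exact and semipositive, $g^*\omega=0$. So $g$ is tangent to the span of the $Z_j$, and $g^*d\eta_j=0$. The closed $(1,0)$-forms $g^*\eta_j$ are holomorphic on $\PP^1$, hence zero. Thus $g^*\Omega_0=0$ and $g$ is constant.
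\end{proof}

Let now $Y$ be as in Theorem A. In case (1) we take $M=Y$ and $\pi=\mathrm{id}$. In case (2) we take $\pi:M\to X$ from Lemma \ref{system}. In both cases we fix the Vaisman system given by that lemma, and put $N=\pi^{-1}(Y)$ and $n=\dim M$. The way nefness is used in the next proposition comes from \cite{dps}.

\begin{proposition}\label{metrics}
For every $\eps>0$ there is a tame plurinegative Hermitian metric $\Omega$ on $N$ such that
\[\Ric(\Omega)\geq-\eps\Omega,\qquad \tau(\Omega)\leq\eps,\qquad \Omega\leq\Omega_0+\ddb\phi,\]
where $\phi$ is an $\Omega_0$-plurisubharmonic function on $M$, smooth on $N$, with $\sup\phi=0$.
\end{proposition}

\begin{proof}
We first find $\phi$ such that $\omega'=\omega+\ddb\phi$ is horizontal on $N$, dominates a positive multiple of $\omega$, and satisfies
\begin{equation}\label{ricci}
\Ric(\omega'+\nu)\geq-\eps\omega'.
\end{equation}
We use local coordinates $(x,t)$ in which $Z_j=\partial/\partial t_j$.

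In case (1), nefness gives a function $u$ with $\Ric(\Omega_0)+\ddb u\geq-\eps\Omega_0$. By averaging, we may assume that $u$ is invariant under the compact group of holomorphic isometries of $\Omega_0$. Then $u$ and the coefficients of $\Omega_0$ do not depend on $t$, so $\Ric(\Omega_0)+\ddb u$ is horizontal. Evaluating it on $\ker\eta_1$, we see that it is $\geq-\eps\omega$. Let $\phi$ be given by Theorem \ref{cherrier} for $\Omega_0$. By uniqueness $\phi$ is invariant too, so $\omega'$ is horizontal. As $\omega'+\nu>0$ and $M$ is compact, $\omega'$ dominates a multiple of $\omega$. Finally,
\[\Ric(\omega'+\nu)=\Ric(\Omega_0)+\ddb u-\eps\,\ddb\phi\geq-\eps\omega'.\]

In case (2), choose $\Theta\geq-\eps\omega_X$, apply Theorem \ref{chengyau} to $\eps\omega_X$, and divide the resulting metric by $\eps$. We get a complete metric $\omega_Y=\omega_X+\ddb\phi$ of bounded curvature on $Y$, which dominates a multiple of $\omega_X$ and has $\Ric(\omega_Y)\geq-\eps\omega_Y$. Being bounded above, $\phi$ extends to an $\omega_X$-plurisubharmonic function on $X$. We pull it back to $M$, so that $\omega'=\pi^*\omega_Y$. In the coordinates $(x,t)$, with $x$ coming from $X$, the metrics $\omega'+\nu$ and $\omega_Y$ have the same determinant. This proves \eqref{ricci}.

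In both cases, normalise $\phi$ by adding a constant, and let $\Omega=\omega'+\delta\nu$ with $0<\delta\leq1$. Then $\Omega\leq\Omega_0+\ddb\phi$, and $\Omega$ is plurinegative by (V3). Since $\Omega^n=\delta^m(\omega'+\nu)^n$, inequality \eqref{ricci} gives $\Ric(\Omega)\geq-\eps\Omega$. The $\Omega$-norms of the horizontal forms $d\eta_j$ are bounded on $N$ and independent of $\delta$, while $\eta_j$ has norm $\delta^{-1/2}$. As $d\Omega=\delta\,d\nu$, we get $\tau(\Omega)=O(\delta^{1/2})$, and we fix $\delta$ so that $\tau(\Omega)\leq\eps$.

By Lemmas \ref{tame} and \ref{norational}, every Hermitian metric on $M$ is tame, which finishes case (1). In case (2), $\Omega$ is uniformly equivalent to $\Omega_0+\pi^*\omega_Y$. It is therefore complete, and (T2) follows by adding the inequalities (T2) for $(M,\Omega_0)$ and for $(Y,\omega_Y)$. A sequence of discs as in (T1) has bounded $\Omega_0$-area, so it subconverges in $M$. The centre of the limit lies in $N$, and by Hurwitz's theorem the whole limit avoids the divisor $\pi^{-1}(D)$.
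\end{proof}

\section{Variations of Holomorphic Discs}

Throughout this section, $(N,\Omega)$ is a tame Hermitian manifold of dimension $n$, and $f$ is a disc of finite area such that
\begin{equation}\label{tail}
A(f)-A(f_r)=O(1-r)\quad\text{as }r\to1.
\end{equation}
The two lemmas below adapt to this setting the tools developed in \cite{oai} for compact hyperbolic \Ka\ manifolds. All polynomials have values in $\CC^n$. By a \textit{polynomial variation} we mean a family of polynomials $w_\zeta(z)$ of bounded degree, depending holomorphically on $\zeta\in\CC$ near $0$, with $w_0=0$.

\begin{lemma}\label{frame}
The disc $f$ extends continuously to $\bar\Delta$. There are a ball $B\subset\CC^n$ centred at $0$ and a holomorphic map $E:\Delta\times B\to N$ with $E(z,0)=f(z)$, such that $V(z)=\partial_wE(z,0):\CC^n\to T_{f(z)}N$ is invertible for all $z$, and:
\begin{itemize}
\item[(a)] the Gram matrix $H=V^*V$ extends continuously to $\bar\Delta$, with $H=I$ on $\partial\Delta$ and $\mean{|H-I|^2}_r=O((1-r)^2)$;
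\item[(b)] $c=V^{-1}f'$ belongs to $H^2$, and $A(f)-A(f_r)=(2\norm c^2+o(1))(1-r)$;
\item[(c)] $\lap|Vp|^2$ is integrable on $\Delta$ for every polynomial $p$;
\item[(d)] for every polynomial variation, the area of $F_\zeta(z)=E(z,w_\zeta(z))$ is a smooth function of $\zeta$ near $0$, which may be differentiated under the integral sign.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{tail}, the disc $t\mapsto f(z+(1-|z|)t)$ has area $O(1-|z|)$. So (T2) gives $|f'(z)|=O((1-|z|)^{-1/2})$. As $N$ is complete, the maps $f_r$ converge uniformly on $\bar\Delta$, and $f$ extends continuously.

The graph of a map $\bar\Delta\to N$ which is continuous, and holomorphic on $\Delta$, has a basis of Stein neighbourhoods in $\CC\times N$; see \cite[Corollary~1.3]{fo} or \cite{po}. On a small such neighbourhood, the pull-back of $TN$ is topologically trivial, hence holomorphically trivial by the Oka--Grauert principle. Let $\xi_1,\ldots,\xi_n$ be a holomorphic frame, seen as vector fields tangent to the factor $N$. Composing their flows for complex times $w_1,\ldots,w_n$ gives an $N$-valued holomorphic map $\Phi(z,y,w)$, defined for $(z,y)$ near the graph and $w$ near $0$. It satisfies $\Phi(z,y,0)=y$ and $\partial_{w_j}\Phi(z,y,0)=\xi_j(z,y)$.

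Let $\xi(z):\CC^n\to T_{f(z)}N$ be this frame along the graph, and let $G=\xi^*\xi$. The function $b=\xi^{-1}f'$ is holomorphic, and $|b|$ is comparable to $|f'|$. The means $\mean{|b|^2}_r$ increase with $r$, so \eqref{tail} forces them to be bounded, i.e. $b\in H^2$. Since $|dG|\leq C(1+|b|)$, the restrictions of $G$ to the circles $|z|=r$ are bounded in $W^{1,2}$. Hence $G|_{\partial\Delta}\in W^{1,2}$.

On $\partial\Delta$, the matrix $G$ is continuous and positive definite. The factorisation theorem of Wiener and Masani \cite{wm} gives a bounded holomorphic matrix $S$ on $\Delta$, with bounded inverse, such that $S^*GS=I$ almost everywhere on $\partial\Delta$. Let $\Pi:L^2(\partial\Delta)\to H^2$ be the orthogonal projection and $v$ a column of $S$. As $GS=(S^*)^{-1}$ on $\partial\Delta$, the function $\Pi(Gv)$ is constant. Denoting by an index $t$ the rotation of angle $t$, we deduce
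\[\Pi\big(G(v_t-v)\big)=\Pi\big((G-G_t)v_t\big).\]
Taking the scalar product with $v_t-v$ gives $\norm{v_t-v}\leq C\norm{G_t-G}_{L^2}\leq C'|t|$. Thus $S'\in H^2$. In particular, $S$ is continuous and invertible on $\bar\Delta$.

Set $E(z,w)=\Phi(z,f(z),S(z)w)$, so that $V=\xi S$ and $H=S^*GS$. Let $\beta=1+|b|+|S'|$, and note that the means $\mean{\beta^2}_r$ are bounded. Since $|dH|\leq C\beta$, integration along the radii gives (a). As $c=S^{-1}b$ and $|f'|^2=c^*Hc$, we get (b).

The function $|Vp|^2$ is the composition of a smooth function with the holomorphic map $(z,f,Sp)$. This map has relatively compact image and derivative $O(\beta)$. So $\lap|Vp|^2=O(\beta^2)$, proving (c). Finally, $|F_\zeta'|^2$ is the value of $\Phi^*\Omega$ on the vector $(1,f',(Sw_\zeta)')$ at the point $(z,f,Sw_\zeta)$. Each of its derivatives in $\zeta$ and $\bar\zeta$ is $O(\beta^2)$, uniformly for small $\zeta$, which proves (d).
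\end{proof}

By (c), we can define a Hermitian form on the space of polynomials by
\[Q(p)=\frac1\pi\int_\Delta\lap|Vp|^2\,dS.\]

\begin{lemma}\label{levi}
Let $e_1,\ldots,e_n$ be the standard basis of $\CC^n$. Then
\begin{equation}\label{trace}
Q(zp)=Q(p)+\norm p^2,\qquad \sum_{j=1}^nQ(e_j)=-\frac1\pi\int_\Delta\Ric(\Omega)(f')\,dS.
\end{equation}
If $\Omega$ is plurinegative, and $w_\zeta$ is a polynomial variation with $\partial_\zeta w_\zeta|_{\zeta=0}=p$, then
\begin{equation}\label{second}
\partial_\zeta\partial_{\bar\zeta}A(F_\zeta)\big|_{\zeta=0}\leq Q(p)+2\tau(\Omega)\norm c\max_{\partial\Delta}|p|^2.
\end{equation}
\end{lemma}

\begin{proof}
We have $\mean{|zVp|^2}_r=r^2\mean{|Vp|^2}_r$ and $\mean{|Vp|^2}_1=\norm p^2$, so the first identity follows from \eqref{green}. Next, $\sum|Ve_j|^2=\tr H$, and $\tr H-n-\log\det H=O(|H-I|^2)$. By \eqref{green} and Lemma \ref{frame}(a), the functions $\lap\tr H$ and $\lap\log\det H$ have the same integral. The latter equals $-\Ric(\Omega)(f')$, because $V$ is a holomorphic frame. This is the second identity.

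For \eqref{second}, let $\gamma$ be the pull-back of $\Omega$ by $(z,\zeta)\mapsto F_\zeta(z)$. Plurinegativity reads
\[\partial_\zeta\partial_{\bar\zeta}\gamma_{z\bar z}+\lap\gamma_{\zeta\bar\zeta}-2\operatorname{Re}\partial_\zeta\partial_{\bar z}\gamma_{z\bar\zeta}\leq0.\]
In terms of $T=\partial_\zeta\gamma_{z\bar\zeta}-\partial_z\gamma_{\zeta\bar\zeta}$, this becomes
\[\partial_\zeta\partial_{\bar\zeta}\gamma_{z\bar z}\leq\lap\gamma_{\zeta\bar\zeta}+2\operatorname{Re}\partial_{\bar z}T.\]
At $\zeta=0$ we have $\gamma_{\zeta\bar\zeta}=|Vp|^2$. Moreover $iT=\partial\gamma(\partial_\zeta,\partial_z,\partial_{\bar\zeta})$, so $|T|\leq\tau(\Omega)|f'||Vp|^2$. By Stokes' theorem,
\[\Big|\frac1\pi\int_{|z|<r}\partial_{\bar z}T\,dS\Big|\leq\mean{|T|}_r.\]
Since $H\to I$ uniformly as $r\to1$, the upper limit of the right-hand side is at most $\tau(\Omega)\norm c\max_{\partial\Delta}|p|^2$. We integrate over $|z|<r$, let $r\to1$, and conclude by Lemma \ref{frame}(c) and (d).
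\end{proof}

\section{Proof of Theorem A}\label{proofA}

We can now prove the main result, which we recall.

\begin{theoremA}
Let $Y$ be a compact Vaisman manifold with $-K_Y$ nef, or the complement of a simple normal crossing divisor $D$ in a compact \Ka\ manifold $X$ with $-(K_X+D)$ nef. For all $k\geq1$ and $R>0$, the $k$-jet of any holomorphic germ $h:(\CC,0)\to Y$ is realised by a holomorphic map $\{|z|<R\}\to Y$.
\end{theoremA}

\begin{proof}
Let $\pi:N\to Y$ be as in Section 3. Since $\pi$ is a submersion, $h$ lifts to a germ in $N$, still denoted by $h$, and it is enough to realise the $k$-jet of the lift. Fix a chart of $N$ around $h(0)$. Choose $\rho>0$ and a ball $B_0\subset\CC^n$ centred at $0$, so small that the maps
\[h_w(z)=h(\rho z)+z^{k+1}w,\qquad |z|\leq2,\quad w\in B_0,\]
take their values in a compact subset of the chart.

For $s\in\RR$, let $\DD_s$ be the set of discs in $N$ with the same $k$-jet at $0$ as $z\mapsto h(\rho e^{s/2}z)$. Fix $s_1>0$ with $\rho e^{s_1/2}\geq R$. We have to show that $\DD_{s_1}$ is not empty. Let $\Omega$ be the metric of Proposition \ref{metrics}, for an $\eps$ to be chosen below, and set
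\[a(s)=\inf\{A(f)\mid f\in\DD_s\}\in[0,+\infty],\]
where areas are measured with $\Omega$.

\medskip
\underline{Fact 1}: There is a constant $A_0>0$, independent of $\eps$, such that $a(0)\leq A_0$.

Each $h_w$ restricts to an element of $\DD_0$. Let $\chi\geq0$ be a smooth function with compact support in $\{|z|<2\}$, equal to $1$ on $\bar\Delta$. Since $\Omega\leq\Omega_0+\ddb\phi$, integration by parts gives
\[\int_\Delta|h_w'|^2\,dS\leq\int\chi\,\Omega_0(h_w')\,dS+\int(\phi\circ h_w)\,\lap\chi\,dS.\]
On the support of $\lap\chi$ we have $|z|\geq1$, so there the affine map $w\mapsto h_w(z)$ has real Jacobian at least $1$. Hence the average of the right-hand side over $w\in B_0$ is at most $C(1+\norm\phi_{L^1(M)})$, with $C$ independent of $\eps$. The $\Omega_0$-plurisubharmonic functions with supremum $0$ on the compact connected manifold $M$ form a bounded subset of $L^1(M)$, and Fact 1 follows.

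\medskip
\underline{Fact 2}: The function $a$ is lower semicontinuous, and the infimum $a(s)$ is attained whenever it is finite.

Let $t_j\to s$, and let $g_j\in\DD_{t_j}$ have bounded area. By (T1), a subsequence converges locally uniformly to a disc $g$. The jets at $0$ converge, so $g\in\DD_s$. By Fatou's lemma, $A(g)$ is at most the lower limit of the areas along this subsequence. Both assertions follow.

\medskip
We now compare $a$ with the function
\[\psi(s)=2A_0e^{6nk^2s},\]
and we fix $\eps$ so that
\begin{equation}\label{epsilon}
\eps\,\psi(s_1)\leq1,\qquad \eps^2\psi'(s_1)\leq1.
\end{equation}
Suppose that $a(s_1)=+\infty$. By Fact 2, $a-\psi$ attains its minimum on $[-1,s_1]$ at some point $s$. By Fact 1, this minimum is at most $a(0)-\psi(0)\leq-A_0$, whereas $a(-1)-\psi(-1)\geq-2A_0e^{-6}>-A_0$. Therefore $-1<s<s_1$ and $a(s)<\psi(s)$. Choose $f\in\DD_s$ with $A(f)=a(s)$. For every $t$ near $s$ we have
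\begin{equation}\label{minimal}
A(g)-\psi(t)\geq A(f)-\psi(s)\qquad\text{for all }g\in\DD_t.
\end{equation}

\underline{Fact 3}: The disc $f$ satisfies \eqref{tail}, and $\norm c^2\leq\psi'(s)$ in the notation of Lemma \ref{frame}.

Indeed, $f_r\in\DD_{s+2\log r}$, so \eqref{minimal} gives
\[A(f)-A(f_r)\leq\psi(s)-\psi(s+2\log r)=(2\psi'(s)+o(1))(1-r).\]
This is \eqref{tail}, and the bound on $c$ follows from Lemma \ref{frame}(b).

\medskip
Thus Section 4 applies to $f$. By \eqref{epsilon}, we have $\eps A(f)\leq1$ and $\tau(\Omega)\norm c\leq1$. Let $\mathcal P$ be the space of polynomials of degree less than $k$, with the norm $\norm\cdot$. It has the orthonormal basis $z^le_j$, where $0\leq l<k$ and $1\leq j\leq n$, and its elements satisfy $\max_{\partial\Delta}|p|^2\leq k\norm p^2$. Consider on $\mathcal P$ the Hermitian form
\[\tilde Q(p)=Q(z^{k+1}p)+2k\norm p^2.\]

\underline{Fact 4}: For every $p\in\mathcal P$ we have $0\leq\tilde Q(p)\leq5nk^2\norm p^2$.

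The variation $w_\zeta=\zeta z^{k+1}p$ does not change the $k$-jet of $f$. So $F_\zeta\in\DD_s$, and $A(F_\zeta)$ has a minimum at $\zeta=0$. By \eqref{second}, $\tilde Q(p)\geq0$. On the other hand, \eqref{trace} and the bound on the Ricci form give
\[\sum_{j=1}^nQ(z^{k+1+l}e_j)\leq n(k+1+l)+\eps A(f)\leq2nk+1\qquad(0\leq l<k).\]
So the trace of $\tilde Q$ is at most $k(2nk+1)+2nk^2\leq5nk^2$. As $\tilde Q$ is positive semidefinite, each of its eigenvalues is bounded by its trace.

\medskip
\underline{Fact 5}: If $p\in\mathcal P$ is the Taylor polynomial of order $k-1$ of $c$, then $\psi''(s)\leq\tilde Q(p)$.

The map $(z,w)\mapsto(z,E(z,w))$ is biholomorphic near the origin. Hence, for $(z,\zeta)$ near the origin, there is a holomorphic function $u(z,\zeta)$ with
\[E(z,u(z,\zeta))=f(e^\zeta z),\qquad u(z,0)=0,\qquad \partial_\zeta u(z,0)=zV^{-1}f'=z\,c(z).\]
Let $w_\zeta$ be the Taylor polynomial of order $k$ of $u(\cdot,\zeta)$. This is a polynomial variation with $\partial_\zeta w_\zeta|_{\zeta=0}=zp$. For small $\zeta$, the map $F_\zeta$ is defined on the whole of $\Delta$, and it has the same $k$-jet as $z\mapsto f(e^\zeta z)$. After a rotation of $\Delta$, which preserves the area, it belongs to $\DD_{s+\zeta+\bar\zeta}$. By \eqref{minimal}, the smooth function $A(F_\zeta)-\psi(s+\zeta+\bar\zeta)$ has a local minimum at $\zeta=0$. Using \eqref{second} and \eqref{trace}, we obtain
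\[\psi''(s)\leq\partial_\zeta\partial_{\bar\zeta}A(F_\zeta)\big|_{\zeta=0}\leq Q(zp)+2k\norm p^2\leq\tilde Q(p).\]

\medskip
Since $\norm p\leq\norm c$, Facts 3, 4 and 5 together give
\[6nk^2\psi'(s)=\psi''(s)\leq5nk^2\norm c^2\leq5nk^2\psi'(s),\]
which is absurd. So $a(s_1)$ is finite and $\DD_{s_1}$ is not empty, as required.
\end{proof}

Taking $k=1$ gives $k_Y\equiv0$, and hence $d_Y\equiv0$ by \cite{ro}. We single out the classical cases.

\begin{corollary}
The Kobayashi--Royden pseudometric and the Kobayashi pseudodistance vanish identically on:
\begin{enumerate}
\item every compact connected \Ka\ manifold with $c_1=0$ in real cohomology, or with semipositive Ricci curvature;
\item the complement in $\PP^n$ of a simple normal crossing hypersurface of degree at most $n+1$;
\item every compact connected Vaisman manifold with vanishing first Bott--Chern class.
\end{enumerate}
\end{corollary}

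\section{Final Remarks}

\begin{remark}
The discs given by Theorem A need not form a normal family as $R\to\infty$. So we do not obtain an entire curve through a prescribed point, and we leave this stronger statement open.
\end{remark}

\begin{remark}
We have allowed a divisor only in the \Ka\ case, where Theorem \ref{chengyau} is available. Thus Theorem A applies to the toric LCK manifolds of \cite{is} only when their anticanonical bundle is nef. For all of them, the vanishing of the pseudodistance is immediate from the dense orbit.
\end{remark}

Vaisman manifolds with vanishing first Chern class are studied in \cite{is2}. The following two examples show that case (1) also gives information on singular varieties, and that its hypothesis cannot be made topological.

\begin{example}
Let $P$ be a weighted homogeneous polynomial in at least three variables, with an isolated singularity at $0$, whose degree is the sum of the weights. Let $\ZZ$ act on $\{P=0\}\setminus\{0\}$ through the element $2\in\CC^*$ of the weighted action. The quotient $Y$ is a submanifold of a diagonal Hopf manifold, so it is Vaisman \cite{ov}. The Poincar\'e residue form is invariant and trivialises $K_Y$, hence $d_Y\equiv0$. Since $Y$ maps onto the hypersurface defined by $P$ in the weighted projective space, this Calabi--Yau orbifold has vanishing Kobayashi pseudodistance too.
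\end{example}

\begin{example}
Let $C$ be a compact curve of genus at least $2$. Remove the zero section from the total space of $K_C^{-1}$ and divide by the fibrewise multiplication by $2$. The result is a Vaisman surface $Y$ with a submersion $\pi:Y\to C$, and $K_Y=\pi^*K_C$. The tautological section, divided by its norm, trivialises $\pi^*K_C^{-1}$ as a smooth bundle. So $c_1(Y)=0$ in $H^2(Y,\ZZ)$, and yet $d_Y\geq\pi^*d_C$ is not zero.
\end{example}

Finally, some metric assumption is necessary in Theorem A. Indeed, there are compact complex threefolds with holomorphically trivial canonical bundle which fibre over curves of genus at least $3$, see \cite{fhp}.

\end{document}
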